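\documentclass[a4paper,10pt]{amsart}
\usepackage[top=0.8in,bottom=0.8in,left=1.25in,right=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\aA}{\mathcal{A}}
\newcommand{\bB}{\mathcal{B}}
\newcommand{\iI}{\mathcal{I}}
\newcommand{\kK}{\mathcal{K}}
\newcommand{\lL}{\mathcal{L}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\pP}{\mathcal{P}}
\newcommand{\vV}{\mathcal{V}}
\newcommand{\yY}{\mathcal{Y}}
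\newcommand{\zZ}{\mathcal{Z}}
\newcommand{\dR}{\mathbf{R}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\DT}{\mathrm{DT}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\ctop}{c_{\mathrm{top}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ch}{ch}

\title{Genus zero Gopakumar-Vafa type cycles for Calabi-Yau 4-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Cao, Maulik and Toda conjectured that the genus zero Gopakumar-Vafa type invariants of a Calabi-Yau 4-fold count one-dimensional stable sheaves of Euler characteristic one. We prove this as an identity of algebraic cycles, modulo rational equivalence on the Chow variety. We also extend it to semistable sheaves of every Euler characteristic, where it becomes a multiple cover formula. Both results hold for all quasi-projective Calabi-Yau 4-folds, in families and equivariantly.
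\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Background}
Let $X$ be a smooth projective Calabi-Yau 4-fold. Klemm and Pandharipande \cite{KP} removed multiple covers from its genus zero Gromov-Witten invariants by writing
\[
\GW_{0,\beta}(\gamma_1,\ldots,\gamma_m)=\sum_{k|\beta}k^{m-3}\,n_{0,\beta/k}(\gamma_1,\ldots,\gamma_m).
\]
The moduli space $M_\beta$ of one-dimensional stable sheaves $F$ with $[F]=\beta$ and $\chi(F)=1$ has a $\DT_4$ virtual class \cite{CL,BJ,OT1}, which depends on an orientation. Let $\tau(\gamma)$ be the slant product of $\gamma\in H^*(X)$ with $\ch_3$ of a universal sheaf.

\begin{conj}\emph{(Cao-Maulik-Toda \cite{CMT})}\label{conj}
There is an orientation of $M_\beta$ such that
\[
n_{0,\beta}(\gamma_1,\ldots,\gamma_m)=\int_{[M_\beta]^{\vir}}\tau(\gamma_1)\cdots\tau(\gamma_m).
\]
\end{conj}

In \cite{CMT} this conjecture and its equivariant versions are checked for fiber classes of an elliptic fibration, for primitive classes on certain products of a CY 3-fold and an elliptic curve, for some local surfaces, and for some local curves in degree at most two. Further examples are in \cite{CW,ChL}, and Cao \cite{Cao} has treated $\oO_{\PP^2}(-1)\oplus\oO_{\PP^2}(-2)$ in all degrees.

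The closest general result is due to Karpov and Thimm \cite{KT}. They adapt Pardon's proof of the MNOP conjecture \cite{Pardon} to CY 4-folds, and obtain the GW/stable pair correspondence with primary insertions and the integrality of the numbers $n_{0,\beta}$. This method perturbs complex structures over simplicial complexes, and its conclusions are in homology. For 3-folds, the question whether such correspondences hold modulo rational equivalence is raised in \cite[\S5.8]{Ob}.

\subsection{Our results}
Let $X$ be a smooth quasi-projective 4-fold with a volume form and an ample line bundle $L$. Let $Z_d$ be the Chow variety of compact effective $1$-cycles of degree $d$, and let $[k]\colon Z_{d/k}\to Z_d$ be multiplication by $k$. Genus zero stable maps and stable sheaves with $\chi=1$ define classes
\[
\GW_0(d),\ \DT_4(d)\in A_1(Z_d)
\]
in the rational Chow group, by pushing forward their virtual classes. For every $n\in\mathbb{Z}$, semistable sheaves with $\chi=n$ define a class $\DT_4(d,n)\in A_1(Z_d)$ through Joyce-Song pairs; see \eqref{def:DT}. When all semistable sheaves are stable, this is again the push-forward of the virtual class of their moduli space.

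To fix signs we introduce \emph{positive} orientations (Definition \ref{def:positive}). Roughly speaking, these have a prescribed sign on every sheaf which becomes supported on rational curves with normal bundle $\oO\oplus\oO(-1)^{\oplus2}$ after a deformation of the formal neighborhood of its support.

\begin{thm}\emph{(Theorem \ref{thm:main})}\label{intro:main}
Positive orientations exist. For any choice of them, and all $d\geqslant1$ and $n\in\mathbb{Z}$, we have in $A_1(Z_d)$
\[
\GW_0(d)=\sum_{k|d}\frac1{k^3}\,[k]_*\DT_4(d/k),\qquad
\DT_4(d,n)=\sum_{k|(d,n)}\frac1{k^2}\,[k]_*\DT_4(d/k).
\]
The same holds for families of CY 4-folds over a smooth base.
\end{thm}

The first identity lifts Conjecture \ref{conj} to rational equivalence and removes the compactness of $X$. The second removes the restriction $\chi=1$. It is a 4-fold counterpart of the multiple cover formula for generalized DT invariants of 3-folds proposed in \cite{JS,Toda}.

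\subsection{Applications I: compact CY 4-folds}
For projective $X$, the curves parametrized by the part of $\DT_4(d,n)$ in class $\beta$ sweep out a cycle $\DT_4^{(m)}(\beta,n)\in A_{m+1}(X^m)$.

\begin{cor}\emph{(Subsection \ref{ss:compact})}\label{cor:compact}
For every projective CY 4-fold $X$, we have in $A_{m+1}(X^m)$
\begin{align*}
\mathrm{ev}_*[\overline{M}_{0,m}(X,\beta)]^{\vir}&=\sum_{k|\beta}k^{m-3}\,\DT_4^{(m)}(\beta/k,1),\\
\DT_4^{(m)}(\beta,n)&=\sum_{k|(\beta,n)}k^{m-2}\,\DT_4^{(m)}(\beta/k,1).
\end{align*}
In particular, Conjecture \ref{conj} holds.
\end{cor}

\subsection{Applications II: local surfaces and local curves}
\begin{cor}\emph{(Subsection \ref{ss:equiv})}\label{cor:equiv}
Let a linear algebraic group $G$ act on $(X,L)$ preserving the volume form. Then $G$-invariant positive orientations exist, and for these both identities of Theorem \ref{intro:main} hold in $A_1^G(Z_d)$. If $G$ is a torus and $Z_d^G$ is proper, the residue invariants satisfy
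\[
\GW_{0,\beta}=\sum_{k|\beta}\frac1{k^3}\,\DT_4(\beta/k).
\]
\end{cor}

This applies to every local surface $\mathrm{Tot}(L_1\oplus L_2)$ and every local curve $\mathrm{Tot}(L_1\oplus L_2\oplus L_3)$ of \cite{CMT}, with no hypothesis on the fixed sheaves. The signs of the fixed components are those induced by a positive orientation. We do not compare them with the explicit signs chosen in \cite{CMT}, or with the canonical orientations of \cite{JU,Karpov}.

\subsection{The method}
The strategy of deforming a neighborhood of each cycle until curves behave generically is Pardon's \cite{Pardon}, following Ionel-Parker \cite{IP}. That only multiples of rational curves survive in top degree on a CY 4-fold is the heuristic of \cite{CMT}, and is proved in homology in \cite{KT}. The comparison of curve counts on the Chow variety appears in \cite{MOOP}.

We carry out this strategy algebraically. After replacing the Chow variety by an affine bundle over it, the formal neighborhood of the universal cycle has unobstructed CY deformations (Section \ref{sec:def}). The moduli spaces of a large deformation algebraize over a regular ring, and the resulting space of cycles has the expected dimension (Section \ref{sec:dim}). Virtual classes extend to this family (Section \ref{sec:vir}). They can therefore be compared at generic points, and a Gysin map brings the result back to $X$ (Section \ref{sec:proof}). The two appendices prove isotropy of cones and orientability in the formal setting.

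\subsection{Notation and convention}
All schemes are Noetherian and defined over $\CC$. Chow groups have rational coefficients, and we use them for schemes of finite type over a regular ring as in \cite[\S20.1]{Fulton}. By Jouanolou's device \cite{Jou}, a scheme quasi-projective over an affine one is the base of an affine bundle with affine total space. Pull-back along an affine bundle is an isomorphism on Chow groups. Differentials of formal schemes and of complete rings are continuous. A sum over $k|\beta$ runs over all pairs $(k,\beta')$ with $k\beta'=\beta$.

\section{Definitions and the main theorem}
From now on $T$ is a smooth quasi-projective variety, $X\to T$ is smooth and quasi-projective of relative dimension four, $\Omega^4_{X/T}$ is trivialized, and $L$ is ample on $X$.

\subsection{Moduli spaces}
Let $Z_d$ be the Chow variety of compact effective $1$-cycles of degree $d$ in the fibers of $X\to T$. Let $\fM_{d,n}$ be the stack of compactly supported one-dimensional semistable sheaves on these fibers, with degree $d$ and $\chi=n$. For $n=1$ there is a fine moduli space $M_d$.

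Fix $l$ such that $w:=n+ld>0$ and $H^1(F\otimes L^l)=0$ for all $F\in\fM_{d,n}$. A \emph{pair} consists of $F\in\fM_{d,n}$ and a non-zero $s\in H^0(F\otimes L^l)$ which does not come from a proper subsheaf of the same slope. Pairs have a fine moduli space $P_{d,n}$ \cite{LeP,JS}. It carries a bundle $\vV$ of rank $w$ with fiber $H^0(F\otimes L^l)$, and $s$ is a nowhere vanishing section of $\vV$.

The maps $M_d\to\fM_{d,1}$ and $P_{d,n}\to\fM_{d,n}$ given by universal sheaves are smooth, of relative dimensions $1$ and $w$. The reductions of $M_d$, $P_{d,n}$ and $\overline{M}_{0,0}(X/T,d)$ have proper maps to $Z_d$, all denoted by $\cyc$.

\subsection{Review of $\DT_4$ virtual classes}
An oriented quadratic bundle $E$ of rank $2v$ has a square root Euler class \cite{EG1}. With rational coefficients it is $\sqrt{e}(E)=2^{-v}\ch_v(\wedge^v_+E-\wedge^v_-E)$, so it makes sense over any of our bases. By the splitting principle,
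\begin{equation}\label{reduction}
\sqrt{e}(E)=\ctop(N)\sqrt{e}(N^\perp/N)
\end{equation}
for an isotropic subbundle $N$. Let $\mathfrak{C}\subset E$ be a cone whose reduction is isotropic, and let $H$ be a trivial hyperbolic plane. Using an isotropic line of $H$, we regard $\oO(-1)$ as an isotropic subbundle of $E\oplus H$ on $\PP(\mathfrak{C}\oplus1)_{\mathrm{red}}$. Set
\begin{equation}\label{sqrtGysin}
\sqrt{0^!_E}\,[\mathfrak{C}]=\mathrm{pr}_*\Big(\sqrt{e}\big(\oO(-1)^\perp/\oO(-1)\big)\cap[\PP(\mathfrak{C}\oplus1)]\Big).
\end{equation}
This is the square root Gysin map of Oh-Thomas \cite{OT1}, by the blow-up formula of Kiem-Park \cite[\S\S4--5]{KiP} applied to $\mathfrak{C}\times\mathbb{A}^1$. By \eqref{reduction} it equals $0^!_N[\mathfrak{C}]$ if $\mathfrak{C}$ lies in a positive maximal isotropic subbundle $N$.

Let $F$ be the universal sheaf on $\fM_{d,n}$. The obstruction theory $\EE=\dR\mathcal{H}om_\pi(F,F)^\vee[-1]$ has rank zero and is self-dual. An \emph{orientation} is a square root of the resulting trivialization of $(\det\EE)^{\otimes2}$. It defines a virtual class of $\fM_{d,n}$ (\cite{OT1}, \cite[Appendix B]{BKP}). For a quasi-projective scheme $Y$ which is smooth over $\fM_{d,n}$ of relative dimension $\rho$, we denote its pull-back by $[Y]^{\vir}\in A_{\dim T+\rho}(Y)$. Concretely, on an affine bundle over $Y$ we choose a self-dual resolution
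\begin{equation}\label{resolution}
\EE\cong[V_0\to V_1\to E\to V_1^\vee\to V_0^\vee]
\end{equation}
with $E$ in degree $-1$. The intrinsic normal cone of $\fM_{d,n}/T$ pulls back to a cone $\mathfrak{C}\subset E$, and $[Y]^{\vir}$ is given by \eqref{sqrtGysin}. The isotropy needed in the relative setting follows from Proposition \ref{prop:isotropy}. We define classes in $A_{\dim T+1}(Z_d)$ by
\begin{gather}
\GW_0(d)=\cyc_*[\overline{M}_{0,0}(X/T,d)]^{\vir},\qquad \DT_4(d)=\cyc_*[M_d]^{\vir},\notag\\
\DT_4(d,n)=\frac1w\,\cyc_*\big(\ctop(\vV/s)\cap[P_{d,n}]^{\vir}\big).\label{def:DT}
\end{gather}
This use of pairs follows \cite{JS,Joyce}. Over stable sheaves $P_{d,n}$ is a $\PP^{w-1}$-bundle with relative tangent bundle $\vV/s$. In particular $\DT_4(d,1)=\DT_4(d)$.

\subsection{Germs and positive orientations}
\begin{defi}
A \emph{CY germ} over a scheme $U$ is a Noetherian formal scheme $\fY$, smooth of relative dimension four over $U$, whose subschemes of definition are projective over $U$ with fibers of dimension at most one. It comes with a trivialization of $\Omega^4_{\fY/U}$ and a line bundle $L$ which is relatively ample on these subschemes.
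\end{defi}

A \emph{family of sheaves} on $\fY$ is a $U$-flat coherent sheaf on a subscheme of definition, with pure one-dimensional fibers. Grothendieck duality for formal schemes \cite{AJL,NS} makes the perfect complex $\dR\mathcal{H}om_\pi(F,F)$ self-dual. The trace is computed by residues and commutes with base change.

A curve in a germ over an algebraically closed field is \emph{balanced} if it is smooth and rational with normal bundle $\oO\oplus\oO(-1)^{\oplus2}$.

\begin{lem}\label{lem:balanced}
Let $F$ be semistable and supported on a disjoint union of balanced curves. Then its stable factors are line bundles on these curves, and $\Ext^2(F,F)=0$.
\end{lem}
\begin{proof}
Suppose first that $F$ is stable, with support $C$ and $I=I_C$. Let $\oO_C(b)$ be a summand of least degree of $F/IF$ modulo torsion. Since $I/I^2$ is globally generated, all line bundle summands of $I^jF/I^{j+1}F$ have degree at least $b$. So the slope of $F$ is at least that of its quotient $\oO_C(b)$, and $F=\oO_C(b)$. The groups $\Ext^i(\oO_C,\oO_C)$ have dimensions $1,1,0,1,1$, which gives the second claim.
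\end{proof}

For such $F$, let $q(F)$ be the number of its stable factors. The Lagrangian $\tau_{\geqslant3}\dR\!\Hom(F,F)$ has rank zero and defines the \emph{standard} orientation at $F$. This is the orientation for which the virtual class is the fundamental class.

\begin{defi}\label{def:positive}
A \emph{smoothing} of a closed point $F_0\in\fM_{d,n}$ is a family of sheaves on a CY germ over $\CC[[\tau]]$ with the following properties. Its closed fiber is $F_0$, on a completion of the fiber of $X$ carrying $F_0$. Its geometric generic fiber $F$ is supported on a disjoint union of balanced curves.

An orientation of $\fM_{d,n}$ is \emph{positive} if, for every smoothing, the unique extension of the orientation at $F_0$ is $(-1)^{q(F)-1}$ times the standard orientation at $F$.
\end{defi}

\begin{thm}\label{thm:main}
Every $\fM_{d,n}$ has a positive orientation. For any positive orientations, we have in $A_{\dim T+1}(Z_d)$
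\begin{align}
\GW_0(d)&=\sum_{k|d}k^{-3}\,[k]_*\DT_4(d/k),\label{main1}\\
\DT_4(d,n)&=\sum_{k|(d,n)}k^{-2}\,[k]_*\DT_4(d/k).\label{main2}
\end{align}
\end{thm}

\begin{rmk}
Positivity is preserved by base change. It determines the orientation on every connected component which contains a smoothable sheaf. The other components contribute zero, because their signs can be reversed in Theorem \ref{thm:main}.
\end{rmk}

The existence statement is Proposition \ref{prop:orientation}. In Sections \ref{sec:def}--\ref{sec:proof} we fix $d$, $n$ and positive orientations, and prove the two identities.

\section{Deformations along the universal cycle}\label{sec:def}
\subsection{Coordinates on the Chow variety}
Embed $X$ in $\PP^N\times T$ by a power $L^a$. Then $Z_d$ is open in the Chow variety $\overline{Z}$ of the closure of $X$. After a Veronese embedding, every curve spans a linear space of dimension greater than $\dim\overline{Z}$. A general hyperplane then contains no component of any cycle in $\overline{Z}$. Two distinct cycles have distinct intersections with a general hyperplane. By Noetherian induction, there are finitely many hyperplanes $H_i$ such that the Chow forms of the $0$-cycles $z\cap H_i$ define a finite injective map
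\[
c\colon\overline{Z}\to\overline{\Pi}:=T\times\prod_i\PP(\mathrm{Sym}^{ad}\CC^{N+1}).
\]
Let $\Pi=\overline{\Pi}\setminus c(\overline{Z}\setminus Z_d)$. Then $c(Z_d)$ is closed in $\Pi$ and has the same Chow groups as $Z_d$.

Choose an affine bundle $B=\Spec A\to\Pi$. Let $\mathcal{C}\subset X\times_TB$ be the reduced subscheme whose fiber at a point over $c(z)$ is the support of $z$, the other fibers being empty. It is projective over $B$. Let $\iI$ be its ideal and $\fX_0$ the completion of $X\times_TB$ along it. This is a CY germ over $B$.

\subsection{Unobstructedness}
Write $\Omega^i$ for relative forms on $\fX_0/B$, and identify $\Omega^3$ with the relative tangent sheaf. Deformations of $\fX_0$ with its volume form are governed by the complex $\Theta=[\Omega^3\to\Omega^4]$ in degrees $0,1$.

\begin{lem}\label{lem:vanishing}
Coherent sheaves on $\fX_0$ have no cohomology in degrees $\geqslant2$. Moreover $\HH^2(\Theta)=0$, and $d\colon H^1(\Omega^2)\to\HH^1(\Theta)$ is surjective.
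\end{lem}
\begin{proof}
The first claim holds on every subscheme of definition, since $B$ is affine and the fibers have dimension at most one. The transition maps on $H^1$ are therefore surjective, and the claim passes to the limit.

For a finite $A$-module $M$, consider the finite $A$-modules
\[
H^i_j(M)=\HH^i\big((\Omega^\bullet/\iI^{j-\bullet}\Omega^\bullet)\otimes_AM\big).
\]
We show that the system $\{H^i_j(M)\}_j$ is pro-zero for $i\geqslant3$. By flatness of $X\times_TB\to B$ and the Artin-Rees lemma, short exact sequences of modules give long exact sequences of pro-modules. By Noetherian induction we may assume that $M=A/\mathfrak{p}$ and that the claim holds for modules of smaller support.

Over the fraction field of $M$ we have a system of finite-dimensional spaces. Its limit is the algebraic de Rham cohomology of a scheme of dimension at most one, which vanishes in degrees $\geqslant3$ \cite{Hart}. So for each $j$ there is $j'$ such that the image of $H^i_{j'}(M)\to H^i_j(M)$ is killed by some $f\notin\mathfrak{p}$. By the claim for $M/fM$, the image of $H^i_{j''}(M)$ lies in $fH^i_{j'}(M)$ for large $j''$. Hence $H^i_{j''}(M)\to H^i_j(M)$ is zero.

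The Milnor sequence now gives $\HH^i(\Omega^\bullet)=0$ for $i\geqslant4$. By the first claim, $\HH^4(\Omega^{\leqslant2})=0$ and $H^1(\Omega^2)\to\HH^3(\Omega^{\leqslant2})$ is surjective. We conclude by the sequence $0\to\Theta[-3]\to\Omega^\bullet\to\Omega^{\leqslant2}\to0$.
\end{proof}

\begin{prop}\label{prop:versal}
There is a formal deformation $\fX$ of the CY germ $\fX_0$ over $R=A[[t_1,\ldots,t_r]]$, with classes $\alpha_1,\ldots,\alpha_r\in H^1(\fX,\Omega^2_{\fX/R})$, such that
\begin{enumerate}
\item the Kodaira-Spencer class of $\partial/\partial t_j$ is $d\alpha_j$;
\item the restrictions of the $\alpha_j$ generate the $A$-module $H^1(\fX_0,\Omega^2/\iI^{10d}\Omega^2)$.
\end{enumerate}
The divisors $H_i\cap\fX_0$ extend to Cartier divisors $D_i\subset\fX$ with maps $D_i\to\PP^N$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:vanishing}, generators of the module in (2) lift to classes $\alpha^0_j\in H^1(\Omega^2)$. By the same lemma, the first order deformation $\sum t_j\,d\alpha_j^0$ extends to all orders, and $L$ and all classes in $H^1(\Omega^2)$ extend with it. Choose lifts $\alpha_j$ of $\alpha_j^0$. Suppose that, in the \v{C}ech complex of $\Theta$ on $\fX$, the Kodaira-Spencer cocycle agrees with $d\alpha_j$ modulo $(t)^m$. The leading coefficients of the difference are cocycles on $\fX_0$. Up to coboundaries they come from $H^1(\Omega^2)$, so we can correct $\alpha_j$ in order $m$ to get agreement modulo $(t)^{m+1}$. The corrections converge.

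The formal scheme $H_i\cap\fX_0$ is affine, because $H_i\cap\mathcal{C}$ is finite over $B$. By smoothness, its inclusion extends to an $R$-morphism from its constant deformation $D_i$ to $\fX$. By Nakayama's lemma and flatness over $\CC[[t]]$, this is the inclusion of a Cartier divisor.
\end{proof}

For a family of sheaves $F$ of degree $d$ on a base change $\fX_U$, the sheaves $F|_{D_i}$ are finite and flat over $U$. Their Chow forms in $\PP^N$ define $c(F)\colon U\to\overline{\Pi}$. At geometric points this depends only on the cycle of $F$. For a family $f\colon\Sigma\to\fX_U$ of genus zero stable maps, $R^1f_*\oO_\Sigma$ vanishes on every fiber. Hence $f_*\oO_\Sigma$ is a family of sheaves compatible with base change, and we put $c(f)=c(f_*\oO_\Sigma)$.

\subsection{Algebraization}
Let $\mathrm{Spf}\,S$ be the completion of $(B\times\mathbb{A}^r)\times_T\Pi$ along the graph of $B\times\{0\}\to\Pi$. So $S$ is a regular $R$-algebra, complete with respect to an ideal $J$ with $S/J=A$. We have a regular embedding $i\colon B\to\Spec S$ and a projection $p\colon\Spec S\to\overline{\Pi}$, with $\Omega_{S/R}=p^*\Omega_{\overline{\Pi}/T}$. Put $S_j=S/J^{j+1}$ and $\delta=\dim R$.

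We consider the following moduli problems over $S$, each \emph{subject to the equation $c=p$}:
\begin{itemize}
\item $\kK$: genus zero stable maps of degree $d$;
\item $\pP$: pairs of type $(d,n)$;
\item $\mM_\lambda$, for a sequence $\lambda=((k_1,d_1),\ldots,(k_\ell,d_\ell))$ with $\sum k_ad_a=d$: tuples of stable sheaves $F_a$ of degree $d_a$ and $\chi=1$, where $c$ means $c(\bigoplus F_a^{\oplus k_a})$.
\end{itemize}
We write $\yY$ for any of them, and $Y$ for the corresponding moduli space of $X/T$.

\begin{prop}\label{prop:alg}
There is a CY germ $\fY$ over $\Spec S$ whose restrictions to the $S_j$ are the completions of $\fX_{S_j}$ along one closed subset. The divisors $D_i$, their maps to $\PP^N$ and the classes $\alpha_j$ are defined on $\fY$. Each moduli problem $\yY$ for $\fY$ is represented by a projective $S$-scheme, or a proper Deligne-Mumford stack in the case of $\kK$, and $\yY\times_SB=Y\times_\Pi B$. Over $S_j$ it agrees with the moduli problem for $\fX_{S_j}$.
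\end{prop}
\begin{proof}
Let $\yY_j$ be the problem for $\fX_{S_j}$. Clearly $\yY_0=Y\times_\Pi B$. Let $\iI$ now denote an ideal of definition of $\fX_S=\fX\widehat{\otimes}_RS$. Some power $\iI^m$ kills the universal sheaves and curves over $\yY_0$. Then $\iI^{m(j+1)}$ kills every object of $\yY_j$. Thus $\yY_j$ is closed in the corresponding moduli space of a projective space over $S_j$.

Take the Fitting supports of the universal sheaves and the coarse spaces of the universal curves, for all our problems. They are compatible as $j$ varies, and form a proper formal scheme $\mathfrak{U}$ over $\mathrm{Spf}\,S$ with a proper adic map $u\colon\mathfrak{U}\to\fX_S$. The complex $\dR u_*\oO$ has bounded coherent cohomology \cite[3.4.2]{EGA}. Its tensor product with the Koszul complex on generators of $J$ has cohomology killed by a power of $\iI$. By Nakayama's lemma, in each affine chart the support of $u_*\oO$ meets $V(J)$ only inside $V(\iI)$. So the closed formal subscheme defined by the kernel of $\oO\to u_*\oO$ is adic and proper over $\mathrm{Spf}\,S$.

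This subscheme and its infinitesimal neighborhoods carry the ample bundle $L$. By Grothendieck's existence theorem \cite[\S5]{EGA} they algebraize, together with the other data, and $\fY$ is their colimit. At closed points $\fY$ has the same complete local rings as $\fX_S$. Every point specializes to a closed point, so $\fY$ is smooth over $S$, its fibers have dimension at most one, and the $D_i$ have finite support over $S$. The moduli problem on any of these algebraized neighborhoods is proper over $S$ and restricts to $\yY_j$ for all $j$. It is therefore independent of the neighborhood.
\end{proof}

Embed a large subscheme of definition of $\fY$ in a projective space over $S$. Chow forms \cite{KM} map all the $\yY$ to a common projective space over $S$. Let $\zZ$ be the union of the scheme-theoretic images, and write $\cyc\colon\yY\to\zZ$. A geometric point of $\zZ$ is determined by a point $\eta$ of $\Spec S$ and a cycle on $\fY_\eta$. Since $\fY_\eta$ contains only finitely many curves, $\zZ$ is finite over $S$.

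\section{Dimensions of spaces of cycles}\label{sec:dim}
Let $\eta\colon S\to K$ be a geometric point, and let $T_\fY$ be the tangent sheaf of $\fY_\eta$. A vector $\theta\in\Hom_S(\Omega_S,K)$ gives a point $\eta+\epsilon\theta$ with values in $K[\epsilon]$, hence a first order deformation $\fY_\theta$. The formal family $\fX_S$ is pulled back from $R$, and algebraization is functorial. So $\fY_\theta$, with its divisors and their maps to $\PP^N$, depends only on the image $\bar\theta$ of $\theta$ in the $\delta$-dimensional space $T_R=\Hom_R(\Omega_R,K)$.

\begin{lem}\label{lem:KS}
Let $C\subset\fY_\eta$ be a reduced curve of degree at most $d$, with ideal $I$. Then the Kodaira-Spencer map $T_R\to H^1(T_\fY/IT_\fY)$ is surjective. If $C$ is a disjoint union of smooth rational curves, so is $T_R\to H^1(T_\fY/I^2T_\fY)$.
\end{lem}
\begin{proof}
We claim that the $\alpha_j$ span $H^1(\Omega^2|_{C'})$ for every one-dimensional subscheme $C'$ of degree at most $10d$ in a fiber of $\fY$. Relative Hilbert schemes are proper over $S$, and $R^1\pi_*$ commutes with base change on curves. So it suffices to check this over closed points of $B$. There the pure part of $C'$ is killed by $\iI^{10d}$, and the claim follows from Proposition \ref{prop:versal}(2). In particular the $\alpha_j$ span $H^1(\Omega^2/I^3\Omega^2)$.

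A computation in local coordinates shows that, at smooth points of $C$, the map $d\colon\Omega^2\to\Omega^3/I\Omega^3$ is surjective and
\[
\Omega^2/I^3\Omega^2\to\Omega^3/I^2\Omega^3\to\Omega^4/I\Omega^4\cong\oO_C\to0
\]
is exact. The functor $H^1$ is right exact on $C$ and kills sheaves with finite support. Both statements now follow from Proposition \ref{prop:versal}(1), the second because $H^1(\oO_C)=0$.
\end{proof}

\begin{prop}\label{prop:dim}
Let $W\subset\zZ$ be closed and irreducible. Suppose that the support $C$ of its geometric generic cycle has $j$ connected components. Then $\dim W\leqslant\delta+j$. If equality holds, these components are balanced curves.
\end{prop}
\begin{proof}
Let $V(\mathfrak{p})$ be the image of $W$ in $\Spec S$, and $K$ an algebraic closure of its function field. The vectors $\theta$ which kill $\mathfrak{p}$ form a space $\mathcal{T}$ with $\dim\mathcal{T}\geqslant\dim W$. Each extends to a derivation of $K$.

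Let $\nu\colon\Sigma\to C$ be the seminormalization, and let $N_\nu$ be the cokernel of the injection $T_\Sigma\to\nu^*T_\fY$. Base change along $1+\epsilon\theta\colon K\to K[\epsilon]$ gives a deformation $\nu_\theta$ of $\nu$ inside $\fY_\theta$. Its source is a locally trivial deformation of $\Sigma$, since the singularities of $\Sigma$ are unions of coordinate axes. Hence $\bar\theta$ lies in the kernel of $T_R\to H^1(N_\nu)$, and this map is surjective by Lemma \ref{lem:KS}.

If $\bar\theta=0$, then $\nu_\theta$ has a class in $H^0(N_\nu)$, linear in $\theta$. Give the components of $\nu_\theta$ the multiplicities of the generic cycle. They satisfy $c=p$ by base change. So if the class vanishes, then $\theta$ kills $p^*\Omega_{\overline{\Pi}/T}$, and $\theta=0$. We obtain
\begin{equation}\label{estimate}
\dim W\leqslant\dim\mathcal{T}\leqslant\delta-h^1(N_\nu)+h^0(N_\nu).
\end{equation}

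Let $r_x\geqslant2$ be the number of branches at a singular point $x\in\Sigma$. The sheaf $T_\Sigma$ consists of the vector fields on the normalization which vanish over these points. As $\nu^*T_\fY$ has degree zero, Riemann-Roch gives
\[
\chi(N_\nu)=4\chi(\oO_\Sigma)-\chi(T_\Sigma)=\chi(\oO_\Sigma)-\sum_x(2r_x-3)\leqslant j.
\]
This proves the bound.

Suppose $\dim W=\delta+j$. Then $\Sigma$ is a disjoint union of $j$ copies of $\PP^1$, and $\nu$ is injective. If $d\nu$ vanished somewhere, $\nu$ would factor through a curve with one ordinary cusp. The argument for \eqref{estimate} applies to that curve, and gives $\dim W\leqslant\delta+j-3$. So $\nu$ is an embedding, with normal bundle $N_C$.

Equality in \eqref{estimate} says that every first order deformation of $C$ in any $\fY_\theta$ comes from $\mathcal{T}$. In particular its normal bundle is a trivial deformation of $N_C$, being a base change of a sum of line bundles. Now take $\xi\in H^1(N_C^\vee\otimes N_C)$, and lift it to $H^1(IT_\fY/I^2T_\fY)$. By Lemma \ref{lem:KS}, the image of this lift in $H^1(T_\fY/I^2T_\fY)$ is the Kodaira-Spencer class of some $\fY_\theta$. This deformation is glued by vector fields vanishing on $C$. So $C$ deforms with it, and $N_C$ deforms by $\xi$. Hence $\xi=0$. A rigid bundle of rank three and degree $-2$ on $\PP^1$ is $\oO\oplus\oO(-1)^{\oplus2}$.
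\end{proof}

\section{Virtual classes in the deformation}\label{sec:vir}
\subsection{Construction}
First let $\yY$ be $\pP$ or $\mM_{(k,d/k)}$, with $\rho=w$ or $\rho=1$ respectively. Since $\yY$ is proper over $S$, the orientation of $\yY_0=Y\times_\Pi B$ extends uniquely to $\yY$. Embed $\yY$ in $Q=Q'\times\Spec S$ with $Q'$ smooth and projective. Let $I$ be its ideal, and put $V_1^\vee=\Omega_{Q/R}|_\yY$.

A deformation of a sheaf over $R$ determines its own $S$-structure through $c$. So the $J$-adic completion of $\yY$ has, over $R$, the deformation theory of sheaves or pairs on $\fX/R$, with no equation imposed. The truncated Atiyah class \cite{HT} on this completion algebraizes to a map
\[
\phi\colon\EE\to[I/I^2\to V_1^\vee].
\]
Its component $\EE\to I/I^2[1]$ is the obstruction to extending the universal sheaf over $V(I^2)$. At a closed point, the relative tangent space of $\yY$ surjects onto $\Ext^1(F,F)$, and an object deforms exactly when its sheaf does. Hence the cone of $\phi$ has $\mathcal{H}^{-1}=0$, and its $\mathcal{H}^0$ is a vector bundle $V_0^\vee$ of rank $\rho$. Thus $\phi$ lifts to a map $\EE\to[I/I^2\to V_1^\vee\to V_0^\vee]$ whose cone lies in degrees $\leqslant-2$.

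At any point where $\Ext^2(F,F)=0$, it follows that $I/I^2\to V_1^\vee$ is injective on the fiber. There $\yY$ is regular of dimension $\delta+\rho$. In the same way, $\mM_\lambda$ is regular of dimension $\delta+\ell$ wherever all $\Ext^2(F_a,F_a)$ vanish, with relative tangent space $\bigoplus\Ext^1(F_a,F_a)$.

Pull everything back to an affine bundle over $Q$ with affine total space. The inclusion of $V^\vee=[V_1^\vee\to V_0^\vee]$ now lifts to $\EE$. For degree reasons the composite $V^\vee\to\EE\to V[2]$ is uniquely null-homotopic. The reduction of $\EE$ by $V^\vee$ is self-dual and lies in degrees $\leqslant-1$, so it is a quadratic bundle $E$ in degree $-1$. We obtain a resolution \eqref{resolution} in which $\phi$ is the identity on $V^\vee$ and a surjection $E\to I/I^2$. This embeds the normal cone $\mathfrak{C}=C_{\yY/Q}$ in $E$.

Each generic point of $\PP(\mathfrak{C})$ is reached by an arc $\Spec K[[\tau]]\to Q$, along which $I$ becomes $(\tau^k)$ for some $k$. The corresponding vector of $E$ represents the obstruction to extending $F$ from order $\tau^k$ to order $\tau^{k+1}$. By Proposition \ref{prop:isotropy}, $\mathfrak{C}_{\mathrm{red}}$ is isotropic. We define
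\[
[\yY]^{\vir}=\sqrt{0^!_E}\,[\mathfrak{C}]\in A_{\delta+\rho}(\yY).
\]

The stack $\kK$ is closed in $\overline{M}\times\Spec S$, where $\overline{M}$ is a smooth stack of genus zero stable maps to a projective space. By \cite{KV} there is a finite flat cover $Q'\to\overline{M}$ by a smooth projective scheme. Normal cones commute with flat base change. So we work on the induced cover of $\kK$, dividing push-forwards by its degree, and omit the cover from the notation. The usual obstruction theory \cite{BF} algebraizes as above and embeds $\mathfrak{C}$ in a bundle $E_1$. We define $[\kK]^{\vir}=0^!_{E_1}[\mathfrak{C}]$, of dimension $\delta+1$. This is \eqref{sqrtGysin} for $E=E_1\oplus E_1^\vee$.

\subsection{Signs and specialization}
\begin{lem}\label{lem:sign}
Near a point whose sheaf $F$ is supported on disjoint balanced curves, $[\yY]^{\vir}$ is $(-1)^{q(F)-1}$ times the fundamental class.
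\end{lem}
\begin{proof}
On the open set where $\Ext^2$ vanishes, $\mathfrak{C}$ is a maximal isotropic subbundle. So the class is the fundamental class times the locally constant ratio of our orientation to the standard one. The hypothesis on $F$ and the value of $q(F)$ persist on a dense open subset of the closure of the given point. Choose an arc $\Spec\CC[[\tau]]\to\yY$ from a closed point into this subset. It is a smoothing, so positivity gives the sign.
\end{proof}

\begin{prop}\label{prop:special}
The class $i^![\yY]^{\vir}$ is the pull-back of $[Y]^{\vir}$ to $Y\times_\Pi B$.
\end{prop}
\begin{proof}
A subscript $0$ denotes restriction to $B$, except that $\mathfrak{C}_0=C_{\yY_0/Q_0}$. Let $\mathrm{Bl}$ be the blow-up of $Q\times\mathbb{A}^1$ along $\yY\times\{0\}$. Its exceptional divisor is $\PP(\mathfrak{C}\oplus1)$. The class $i^![\mathrm{Bl}]$ is the class of the blow-up of $Q_0\times\mathbb{A}^1$, plus a class $\xi$ supported on the exceptional divisor. Intersecting with this divisor gives
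\[
i^![\PP(\mathfrak{C}\oplus1)]=[\PP(\mathfrak{C}_0\oplus1)]+c_1(\oO(-1))\cap\xi.
\]
By \eqref{reduction}, the last term contributes $\sqrt{e}(E\oplus H)\cap\xi=0$ to \eqref{sqrtGysin}. So $i^![\yY]^{\vir}=\sqrt{0^!_E}\,[\mathfrak{C}_0]$.

It remains to see that $\mathfrak{C}_0\subset E$ is the pull-back of the intrinsic normal cone of the stack $\fM$ of sheaves on $X/T$. The map $\yY_0\to\fM$ is smooth, and the truncated cotangent complex of $\fM/T$ pulls back to
\[
[I_0/I_0^2\to\Omega_{Q_0/T}|_{\yY_0}\to\Omega_{\yY_0/\fM}].
\]
Our surjection $E\to I_0/I_0^2$ represents the obstruction class. Since we work on an affine scheme, it is part of a chain map representing the obstruction theory of $\fM$. The remaining part is a map $V^\vee\to[\Omega_{Q_0/T}\to\Omega_{\yY_0/\fM}]$. By surjectivity its cone is a shifted vector bundle. Both complexes have rank $\dim Q'+\dim\Pi-\dim T-\rho$, so this map is a quasi-isomorphism. Hence the intrinsic normal cone pulls back to $\mathfrak{C}_0$. The argument for stable maps is the same, with $\fM=Y$ and $V_0=0$.
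\end{proof}

\section{Proof of the main theorem}\label{sec:proof}
We prove the following identities in $A_{\delta+1}(\zZ)$, where $\zeta_k=\cyc_*[\mM_{(k,d/k)}]^{\vir}$:
\begin{align}
\cyc_*[\kK]^{\vir}&=\sum_{k|d}k^{-3}\zeta_k,\label{fam1}\\
\cyc_*\big(\ctop(\vV/s)\cap[\pP]^{\vir}\big)&=w\sum_{k|(d,n)}k^{-2}\zeta_k.\label{fam2}
\end{align}
These imply the theorem. Indeed, apply $i^!$ and push forward to $c(Z_d)\times_\Pi B$. By Proposition \ref{prop:special} we get the pull-backs of \eqref{main1} and \eqref{main2} along an affine bundle.

\subsection{Stable sheaves and stable maps}
The images of $\kK$ and of the $\mM_{(k,d/k)}$ consist of connected cycles. By Proposition \ref{prop:dim}, their union has dimension at most $\delta+1$. So it suffices to compare the coefficients in \eqref{fam1} of a component $W$ of dimension $\delta+1$. Its geometric generic cycle is $kC$ for some $k$ and a balanced curve $C$.

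By Lemma \ref{lem:balanced}, the fiber of $\mM_{(k',d/k')}$ over $kC$ is empty unless $k'=k$, when it is the single point $\oO_C$. By Lemma \ref{lem:sign}, the coefficient of $W$ is $1$ in $\zeta_k$ and $0$ in the other $\zeta_{k'}$.

The reduced fiber of $\kK$ is $\overline{M}_{0,0}(C,k)$, whose closure has dimension $\delta+2k-1$. At a point $f$ of this fiber, the tangent space of $\kK$ over $R$ has dimension $2k-2+h^0(f^*N_C)=2k-1$. So near $f$ the stack $\kK$ lies in a regular stack of dimension $\delta+2k-1$, and hence equals it. The coefficient of $W$ is therefore given by the Aspinwall-Morrison formula (see \cite{GP}):
\[
\int_{\overline{M}_{0,0}(\PP^1,k)}\ctop\big(R^1\pi_*f^*\oO(-1)^{\oplus2}\big)=\frac1{k^3}.
\]
This proves \eqref{fam1}.

\subsection{Semistable sheaves}
Semistable sheaves can have disconnected support, so the image of $\pP$ is too large for the same argument. We cut it down by localizing $\ctop(\vV/s)$.

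\medskip\noindent\textbf{A generic endomorphism.}
Let $\mathcal{D}\subset\fY\times_S\zZ$ be a high order infinitesimal neighborhood of the support of the universal cycle. Let $x_1,\ldots,x_b$ generate $H^0(\oO_{\mathcal{D}})$ as an $S$-module, and put $x=\sum u_ix_i$ with $u\in\mathbb{A}^b$. This function acts on all universal sheaves over $\yY\times\mathbb{A}^b$.

On $\pP\times\mathbb{A}^b$ we get a section $xs$ of $\vV/s$. By stability of the pair, it vanishes exactly where $x$ acts on $F$ as a scalar. Let $\xi$ be its localized top Chern class applied to $[\pP]^{\vir}\times[\mathbb{A}^b]$.

Call $\lambda$ \emph{admissible} if all $nd_a/d$ are integers. Let $\mM_\lambda^\circ$ be the closure of the locus where all $\Ext^2(F_a,F_a)$ vanish. On $F_a$ the function $x$ acts by a scalar $x^{(a)}$. Let $\xi_\lambda$ be the refined intersection of $[\mM^\circ_\lambda\times\mathbb{A}^b]$ with the $\ell-1$ equations $x^{(1)}=\cdots=x^{(\ell)}$. We claim that
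\begin{equation}\label{inclusion}
\cyc_*\xi=\sum_{\lambda\ \mathrm{admissible}}\frac{(-1)^{\ell-1}}{\ell!}\prod_{a=1}^\ell\frac{wd_a}{dk_a}\cdot\cyc_*\xi_\lambda.
\end{equation}

All these classes have dimension $\delta+b+1$. They are supported on the locus in $\zZ\times\mathbb{A}^b$ where $x$ is constant on the support of the cycle. By Stein factorization, over a cycle with $j$ connected components this is a linear condition of codimension $j-1$ on $u$. By Proposition \ref{prop:dim}, the locus has dimension at most $\delta+b+1$. So \eqref{inclusion} can be checked at the geometric generic point $(z,u)$ of a component of this dimension. There
\[
z=m_1C_1+\cdots+m_jC_j
\]
with disjoint balanced curves $C_i$, and $u$ is generic in the linear subspace. We may assume that all $n\deg(C_i)/d$ are integers, since otherwise all fibers are empty. Let $G_i$ be the line bundle on $C_i$ of slope $n/d$, and put $w_i=h^0(G_i\otimes L^l)=w\deg(C_i)/d$.

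The derivative $\partial_ix$ of $x$ along a non-zero section of $N_{C_i}$ is non-zero. To see this, pass to a complete local flat extension of the local ring of $\zZ$ with residue field $K$. The conormal sheaf of $\bigsqcup C_i$ in $\mathcal{D}$ is then globally generated, so the graded pieces of its infinitesimal neighborhoods have no $H^1$. By the theorem on formal functions, $x_1,\ldots,x_b$ span the functions on the first neighborhood of $\bigsqcup C_i$ in the fiber. Thus the values $x(C_i)$ and the derivatives $\partial_ix$ are independent linear forms in $u$.

\medskip\noindent\textbf{The multiplicity of $\xi$.}
Since $\partial_ix\neq0$, the function $x$ is not a scalar on the non-split self-extension of $G_i$. So the zeros of $xs$ over $(z,u)$ are the pairs with $F=\bigoplus G_i^{\oplus m_i}$. They form $\prod\mathrm{Gr}(m_i,w_i)$. The closure of this set has codimension $\sum m_i^2-1$ in $\pP\times\mathbb{A}^b$, which is regular there.

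The image of the derivative of $xs$ contains $\End(F)s/s$, which has dimension $\sum m_i^2-1$. Indeed, deforming two copies of $G_i$ to their non-split extension changes $x$ by a nilpotent matrix of rank one, and these span $\mathfrak{sl}_{m_i}$. Varying $u$ gives the scalars on each $C_i$. Hence the zero scheme is regular along the fiber. Its excess bundle is $\vV/\End(F)s$, the tangent bundle of the product of Grassmannians. By Lemma \ref{lem:sign}, the multiplicity of $\cyc_*\xi$ is
\[
(-1)^{\sum m_i-1}\prod_i\binom{w_i}{m_i}.
\]

\medskip\noindent\textbf{The multiplicity of $\xi_\lambda$.}
The points of $\mM_\lambda$ over $z$ are the maps $a\mapsto i(a)$ with $\deg C_{i(a)}=d_a$ and $\sum_{i(a)=i}k_a=m_i$. They lie in the regular locus of $\mM_\lambda^\circ$. If $i(a)=i(a')=i$, the derivative of $x^{(a)}-x^{(a')}$ along $(v_1,\ldots,v_\ell)\in\bigoplus H^0(N_{C_{i(a)}})$ is $(v_a-v_{a'})\partial_ix$. Varying $u$ changes the values on different curves independently. So the $\ell-1$ equations are transverse, and each point counts once.

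Now \eqref{inclusion} is the coefficient of $\prod y_i^{m_i}$ in the identity
\[
1-\prod_i(1-y_i)^{w_i}=\sum_{\ell\geqslant1}\frac{(-1)^{\ell-1}}{\ell!}\Big(\sum_{i}\sum_{k\geqslant1}\frac{w_i}{k}\,y_i^k\Big)^\ell.
\]

\medskip\noindent\textbf{Conclusion.}
Push \eqref{inclusion} forward to $A_{\delta+b+1}(\zZ\times\mathbb{A}^b)=A_{\delta+1}(\zZ)$. The terms with $\ell\geqslant2$ vanish, being intersections with principal divisors. The sequence $\lambda=(k,d/k)$ is admissible exactly when $k|n$, and its coefficient is $w/k^2$. For this $\lambda$ we have $\cyc_*[\mM^\circ_\lambda]=\zeta_k$, by the computation of coefficients in the previous subsection. This proves \eqref{fam2}, and hence Theorem \ref{thm:main}. \qed

\section{Applications}
\subsection{Compact CY 4-folds}\label{ss:compact}
Let $T$ be a point and $X$ projective. A map from a smooth projective variety $V$ to $Z_d$ determines a cycle on $V\times X^m$ with fibers $z\times\cdots\times z$. These cycles are compatible with pull-back. Applying this to resolutions of curves and surfaces in $Z_d$, we obtain a well-defined homomorphism
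\[
u_m\colon A_1(Z_d)\to A_{m+1}(X^m),\qquad u_m\circ[k]_*=k^mu_m.
\]
The homology class of a cycle is locally constant on $Z_d$. Let $\DT_4^{(m)}(\beta,n)$ be the image under $u_m$ of the part of $\DT_4(d,n)$ in class $\beta$.

\begin{proof}[Proof of Corollary \ref{cor:compact}]
The forgetful map $\overline{M}_{0,m}\to\overline{M}_{0,0}$ is flat and compatible with virtual classes. Its fiber at a map with cycle $z$ pushes forward to $z\times\cdots\times z$. So $u_m$ sends $\GW_0(d)$ to $\mathrm{ev}_*[\overline{M}_{0,m}]^{\vir}$, and the two identities follow from Theorem \ref{thm:main}. The class $\ch_3$ of a family of sheaves is its cycle. Hence the pairing of $\DT_4^{(m)}(\beta,1)$ with $\gamma_1\times\cdots\times\gamma_m$ is $\int_{[M_\beta]^{\vir}}\prod\tau(\gamma_i)$. By \cite{OT2}, the virtual class agrees in rational homology with the one used in \cite{CMT}. Conjecture \ref{conj} follows by induction on the degree.
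\end{proof}

\subsection{Equivariant classes}\label{ss:equiv}
\begin{proof}[Proof of Corollary \ref{cor:equiv}]
Let $U$ be an open subset of a representation of $G$, with complement of large codimension, on which $G$ acts freely with quasi-projective quotient $T$. Apply Theorem \ref{thm:main} to $X\times^GU\to T$. Its moduli spaces are obtained from those of $X$ by the same construction. Since $U$ is connected, their orientations are the $G$-invariant orientations for $X$. The relative Chow groups and virtual classes are by definition the equivariant ones \cite{EG2}. This proves the first assertion.

If $G$ is a torus and $Z_d^G$ is proper, localization defines a degree map on $A_*^G(Z_d)$ which commutes with $[k]_*$. By virtual localization \cite{GP,OT1}, it sends our classes to the residue invariants. For a local surface or local curve, the compact cycles fixed by the fiberwise CY torus lie in the zero section, so $Z_d^G$ is proper.
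\end{proof}

\appendix
\section{Isotropy of obstructions}
The point of the next proof is that a curve is covered by two affine sets. This allows us to choose a curvature whose square vanishes identically.

\begin{prop}\label{prop:isotropy}
Let $K\supset\CC$ be a field, and $\fY$ a CY germ over $\Lambda=K[\tau]/\tau^{2k+1}$. Let $F'$ be a family of sheaves over $\Lambda/\tau^k$ with closed fiber $F$. Then the obstruction $o\in\Ext^2(F,F)$ to extending $F'$ over $\Lambda/\tau^{k+1}$ is isotropic for the Serre pairing.
\end{prop}
\begin{proof}
\emph{Step 1: a dg model.} We may assume that the underlying space of $\fY$ is the support $C$ of $F$. Cover it by two dense affine open sets $U_0,U_1$, and choose finite locally free resolutions of $F$ on them. After adding trivial complexes, the two resolutions have equal ranks, so they are isomorphic at the generic points of $C$. Removing finitely many points of $U_{01}$ from $U_0$, we can glue them to a global resolution $(\mathcal{E}_0,\partial)$. Lift the graded bundle $\mathcal{E}_0$ to a graded bundle $\mathcal{E}$ on $\fY$.

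Let $\aA$ be the graded algebra of triples
\[
(a_0,a_1,a)\in\End\mathcal{E}(U_0)\times\End\mathcal{E}(U_1)\times\End\mathcal{E}(U_{01})[y,dy],\qquad a|_{y=i}=a_i.
\]
A \emph{connection} is an operator $\nabla=d_y+a$ with $a\in\aA^1$ and $a\equiv\partial$ modulo $\tau$. The complex $\aA/\tau$ computes $\Ext^*(F,F)$. Resolutions of $F'$ on $U_0$ and $U_1$ give a connection $\nabla$ which is flat modulo $\tau^k$, and the leading coefficient of $\nabla^2$ represents $o$ up to sign (see \cite{FIM}).

\emph{Step 2: a second connection.} The deformation $(\fY,\mathcal{E})$ is trivial on each $U_i$. This gives lifts $\partial_i$ of $\partial$ over $\Lambda$ with $\partial_i^2=0$. On $U_{01}$ we have $\partial_1=\Psi\partial_0\Psi^{-1}$, where $\Psi\equiv1$ modulo $\tau$ is an automorphism of the pair $(\oO,\mathcal{E})$. Put $\Psi^y=\exp(y\log\Psi)$. The operator $\Psi^y\partial_0\Psi^{-y}$ is $\oO$-linear, polynomial in $y$, and has square zero. It defines a connection $\nabla'$ whose curvature lies in the ideal $\mathcal{J}$ of multiples of $dy$. Note that $\mathcal{J}^2=0$.

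\emph{Step 3: supports.} Let $O$ be any of the three rings $\oO(U_\alpha)$. Let $O'$ be the Thom-Sullivan algebra of the Godement resolution of $\oO$ on $\Spec O\setminus U_\alpha$. Replace $O$ by the quasi-isomorphic commutative dg algebra $O\times_{O'}O'[v,dv]$, formed with evaluation at $v=0$. Evaluation at $v=1$ is a surjection onto $O'$ whose kernel computes local cohomology along $U_\alpha$. These constructions are functorial and $\Lambda$-flat. With these coefficients we get an exact sequence
\[
0\to\aA_c\to\aA\to\aA'\to0.
\]
Since $\partial$ is exact away from $C$, both $\aA'$ and its ideal of multiples of $dy$ are acyclic modulo $\tau$.

By the Bianchi identity, the leading coefficient of a curvature is closed. So we can correct $\nabla$ order by order, within $\tau^k\aA$, until $\nabla^2\in\tau^k\aA_c$. In the same way we correct $\nabla'$ within $\mathcal{J}$, until $\nabla'^2\in\mathcal{J}\cap\aA_c$. By acyclicity, the two flat connections on $\aA'$ are gauge equivalent. Lifting the gauge transformation, we may assume that $\nabla-\nabla'\in\aA_c$, and we still have $\nabla'^4=0$. The transgression formula
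\[
\mathrm{str}(\nabla^4)-\mathrm{str}(\nabla'^4)=d\int_0^12\,\mathrm{str}\Big((\nabla-\nabla')\big(\nabla'+t(\nabla-\nabla')\big)^2\Big)dt
\]
shows that $\mathrm{str}(\nabla^4)$ vanishes in $H^4_C(\fY,\oO)$. Its image under the trace $H^4_C(\fY,\oO)\to\Lambda$ is $\tau^{2k}\langle o,o\rangle$. Hence $\langle o,o\rangle=0$.
\end{proof}

\section{Existence of positive orientations}
A Lagrangian $\Lambda$ in a self-dual complex orients it, by identifying its determinant with $\det\Lambda\otimes\det\Lambda^\vee$. On the canonical bundle of a 3-fold, the projection provides such a Lagrangian (see \cite{CL,OT1}). We imitate this projection using three sections which vanish on the diagonal.

\begin{prop}\label{prop:orientation}
The stack $\fM_{d,n}$ has a positive orientation.
\end{prop}
\begin{proof}
\emph{Step 1: the Serre pairing.} Let $F$ be a family of sheaves on a CY germ $\fY$ over an affine scheme $U$, with Fitting support $\Gamma$. Let $W=\Gamma\times_U\Gamma$, with the involution $\iota$ exchanging the factors. We work in the $\iota$-equivariant derived $\infty$-category of $W$. Pure one-dimensional sheaves are Cohen-Macaulay. So $\mathcal{G}=F^\vee\boxtimes F$ is a shifted $U$-flat sheaf on $W$, with Grothendieck dual $\iota^*\mathcal{G}[8]$ over $U$. Put $\Phi(-)=\dR\Gamma(W,\mathcal{G}\otimes-)$.

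Let $\bB$ and $\mathbb{I}$ be the derived restrictions to $W$ of the structure sheaf and the ideal of the diagonal of $\fY\times_U\fY$. Then $\Phi(\bB)=\dR\!\Hom(F,F)$. The volume form and the Gysin map of the diagonal give an invariant map $\vartheta\colon\bB\to\oO_W[4]$. The trace of $\fY$ is this Gysin map followed by the trace of $\fY\times_U\fY$. Hence the Serre pairing is induced by the form $\bB\otimes\bB\to\bB\xrightarrow{\vartheta}\oO_W[4]$.

\emph{Step 2: a Lagrangian.} Let $\lL=L^m\boxtimes L^m$, linearized so that $\iota$ acts by $-1$ over the diagonal. For $m\gg0$, the powers $\lL^j$ with $j\geqslant1$ have no higher cohomology on $W$, and invariant sections of $\mathbb{I}\otimes\lL$ generate its $\mathcal{H}^0$. A triple $\sigma$ of such sections defines a Koszul algebra $\bB_\sigma$ on $(\lL^{-1})^{\oplus3}$, with a map of commutative algebras $\bB_\sigma\to\bB$.

The restriction of $\vartheta$ lies in $\HH^4(W,\bB_\sigma^\vee)$. This group vanishes, because the fibers of $W$ have dimension two and $H^{4-j}(\lL^j)=0$ for $j=1,2,3$. Choose a null-homotopy $h$, and make it invariant by averaging. It makes $\bB_\sigma\to\bB$ isotropic.

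On a geometric fiber, a general $\sigma$ has no common zero off the diagonal, and gives three independent cotangent vectors at every point of $\Gamma$. Indeed, these conditions fail in codimension three on a surface and in codimension two on a curve. We claim that, for such $\sigma$ and any $h$,
\[
\bB_\sigma\to\bB\to\bB_\sigma^\vee[4]
\]
is an exact triangle. Off the diagonal all terms vanish. At a point of the diagonal, complete $\sigma$ by $\sigma_4$ to generators of the ideal of the diagonal. Then $\bB$ is the cone of $\sigma_4$ on $\bB_\sigma$, and the second arrow is its connecting map to $\bB_\sigma[1]$, up to a unit. The tautological null-homotopy induces an isomorphism $\mathrm{Cone}(\bB_\sigma\to\bB)\to\bB_\sigma[1]$. Any other null-homotopy changes this map by a multiple of $\sigma_4$, so it remains an isomorphism. Thus $\Phi(\bB_\sigma)$ is a Lagrangian in $\dR\!\Hom(F,F)$.

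\emph{Step 3: independence of choices.} Let $\sigma$ range over triples in a finite-dimensional space of generating sections, and choose $h$ over the product of $U$ with this affine space. The locus where we get a Lagrangian is open, and its geometric fibers over $U$ are non-empty and irreducible. So the resulting orientation descends to an orientation $o_m$ on $U$. Two spaces of sections lie in a third, and two null-homotopies are joined by an affine line. So $o_m$ is independent of the choices, and is compatible with any given base change for $m\gg0$.

As $\fM_{d,n}$ is of finite type, we get an orientation $o_m$ of it for all $m\gg0$. It has only finitely many orientations, so one of them equals $-o_m$ for infinitely many $m$. To see that this one is positive, it suffices to show that $o_m$ is $(-1)^{q(F)}$ times the standard orientation for any $F$ as in Lemma \ref{lem:balanced} and $m\gg0$.

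\emph{Step 4: the sign.} Degenerate $F$ to the direct sum of its stable factors $F_a$. The group $\Ext^2$ vanishes throughout, so the ratio of the two orientations is unchanged. Both Lagrangians now split into parts indexed by pairs $(a,b)$. Every part has Euler characteristic zero. For $\Phi(\bB_\sigma)$ this holds because $(1-\lL^{-1})^3$ vanishes on a surface. For $a\neq b$, both Lagrangians therefore orient $\dR\!\Hom(F_a,F_b)\oplus\dR\!\Hom(F_b,F_a)$ in the same way as its first summand does.

It remains to show that the ratio is $-1$ when $F$ is a line bundle on a balanced curve $C$. A general $\sigma$ cuts out the reduced diagonal of $C\times C$, with excess bundle $N=(L^{2m}|_C)^{\oplus3}/T_C$. So the cohomology sheaves of $\mathcal{G}\otimes\bB_\sigma$ are $\omega_C\otimes\wedge^jN^\vee$ in degree $3-j$. The bundle $N$ is globally generated, of rank two and degree $\kappa-2$, where $\kappa=6m\deg C$. Hence the cohomology of $\Phi(\bB_\sigma)$ has dimensions $\kappa-1,\kappa,1$ in degrees $2,3,4$.

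It follows that $\Phi(\bB_\sigma)$ is the sum of $\tau_{\geqslant3}\dR\!\Hom(F,F)$ and a Lagrangian $V[-2]\oplus V^\vee[-3]$ in the zero complex, with $\dim V=\kappa-1$. Write the zero complex as $[V\to V\oplus V^\vee\to V^\vee]$. This Lagrangian and the zero Lagrangian $[V^\vee\to V^\vee]$ differ by exchanging the maximal isotropic subspaces $V$ and $V^\vee$. So the ratio is $(-1)^{\kappa-1}=-1$.
\end{proof}

\end{document}
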